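\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\xnat{X^{\natural}}
\def\cO{{\mathcal O}}
\def\cD{{\mathcal D}}
\def\cA{{\mathcal A}}
\def\cE{{\mathcal E}}
\def\cP{{\mathcal P}}
\def\cS{{\mathcal S}}
\def\cR{{\mathcal R}}
\def\cC{{\mathcal C}}
\def\cL{{\mathcal L}}
\def\cT{{\mathcal T}}
\def\cH{{\mathcal H}}
\def\C{{\mathbb C}}
\def\Al{{\mathbb A}}
\def\DR{\operatorname{DR}}
\def\Ch{\operatorname{Ch}}
\def\Gr{\operatorname{Gr}}
\def\Exp{\operatorname{Exp}}
\def\Hom{\operatorname{Hom}}
\def\hot{\mathbin{\widehat\otimes}}
\def\lot{\otimes^{L}}
\def\too{\longrightarrow}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem*{RL}{Theorem of Rothstein and Laumon}
\newtheorem*{Sim}{Simpson's Theorem}

\begin{document}

\title{Holonomicity and exponential type on abelian varieties}
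\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $Y=V/\Lambda$ be a complex abelian variety of dimension $g$, let $X$ be
its dual, and let $\pi:\xnat\to X$ be the moduli space of line bundles with
flat connection on $Y$. Rothstein \cite{Ro} and Laumon \cite{L2} showed that
Mukai's transform \cite{Mu} lifts to an equivalence
\begin{equation}
D^b_{coh}(\cD_Y)\too D^b_{coh}(\cO_{\xnat}),\qquad M\mapsto\widehat M .
\end{equation}
The problem of recognizing the transforms of holonomic modules was raised in
\cite[\S6]{Ro}. The criterion given there rests on duality, and to apply it
one has to transform back to $Y$. The main advance since then is due to
Schnell \cite{Sch}. He proved that the transform of a holonomic module is a
perverse coherent sheaf whose jump loci are finite unions of linear
subvarieties. These conditions are not sufficient, since every vector bundle
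satisfies them. He conjectured that the image should have a description in
terms of the hyperk\"ahler geometry of $\xnat$.

In this paper we determine the image, by a growth condition. The result is a
theorem of Paley--Wiener type. It does not use the hyperk\"ahler metric, and
we do not address that formulation of the problem.

Set $R=\C[\Lambda]$. Monodromy identifies the complex manifold $\xnat$ with the
torus $T=\operatorname{Spec}R$, which has a different algebraic structure.
Write $\chi_x$ for the character corresponding to $x$, choose a basis
$\lambda_1,\dots,\lambda_{2g}$ of $\Lambda$, and put
$|x|=\max_i\bigl|\log|\chi_x(\lambda_i)|\bigr|$. For $U\subset X$ open in the
classical topology, let $\cE(U)$ consist of the holomorphic functions on
$\pi^{-1}(U)$ which satisfy an estimate
\begin{equation}
|f(x)|\le Ce^{C|x|}
\end{equation}
over each compact subset of $U$. We say that such functions have {\it
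exponential type}. The algebraic functions of $\xnat$ grow polynomially in
$|x|$, so $\cE$ is an algebra over $\cA=\pi_*\cO_{\xnat}$. It is also an algebra
over $R$. For $F\in D^b_{coh}(\cO_{\xnat})$ we set
\begin{equation}
F^{exp}=\cE\lot_{\cA}\pi_*F .
\end{equation}
On the other side, let $p:V\to Y$ be the universal cover and let $\DR$ be the
analytic de Rham functor. The {\it Alexander complex} of $M$ is the complex of
$R$-modules
\begin{equation}
\Al(M)=R\Gamma_c(V,\,p^{-1}\DR(M)) .
\end{equation}
Think of $M$ as a system of differential equations on $V$ with periodic
coefficients. Then $\Al(M)$ is, up to a shift, the topological dual of the
complex of its entire solutions.

\begin{Thm}\label{main}
For $M\in D^b_{coh}(\cD_Y)$ the following are equivalent.
\begin{enumerate}
\item[(a)] The cohomology modules of $M$ are holonomic.
\item[(b)] The cohomology of $\Al(M)$ is finitely generated over $R$.
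\item[(c)] In the derived category of $\cE$-modules, $\widehat M^{exp}$ is
isomorphic to a bounded complex whose terms have the form $\cE^{r}$,
$r<\infty$.
\end{enumerate}
When they hold, $\widehat M^{exp}\simeq \Al(M)\lot_R\cE$.
\end{Thm}

No regularity is assumed. That (a) implies (b) is a well-known consequence of
Kashiwara's constructibility theorem \cite{Ka}; for holonomic $M$ the complex
$\Al(M)$ is the Mellin transform studied in \cite{GL}, \cite{Sch} and
\cite{BSS}. The converse says that a single global finiteness condition forces
constructibility at every point.

For vector bundles the answer is quite concrete, and it has an algebraic
counterpart in terms of the good filtrations of \cite[\S7]{Ro}.

\begin{Thm}\label{bundles}
For an algebraic vector bundle $F$ on $\xnat$ the following are equivalent.
\begin{enumerate}
\item $F$ is the transform of a holonomic complex.
\item $F$ has a global holomorphic frame of exponential type.
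\item $F$ has a good filtration such that $\Gr F$, a sheaf on $X\times V^*$,
restricts to a homogeneous bundle on $X\times\{\xi\}$ for general $\xi$.
\end{enumerate}
\end{Thm}

The equivalence of (2) and (3) is an Oka principle with growth, whose statement
does not involve $\cD$-modules.

Given a holonomic module $M$, one may compare a basis of $\widehat M$ coming
from $\Al(M)$ with a basis of rational sections. The result is a matrix of
meromorphic functions on $\xnat$, the {\it twisted period matrix} of $M$. For
the module attached to a subvariety, it is made up of integrals of
multivalued forms $\exp(\int\omega)\,\eta$, viewed as functions of the
connection $\omega$. Our last theorem determines how transcendental these
functions are. Let $G(M)$ be the Tannaka group of $M$ with respect to
convolution \cite{KW1}, \cite{Kr2}.

\begin{Thm}\label{periods}
The entries of the twisted period matrix of a holonomic module $M$ generate a
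field of transcendence degree $\dim G(M)$ over the compositum of $\C(\xnat)$
and $\C(T)$.
\end{Thm}

The proof that (b) implies (a) has two parts. First suppose that the
characteristic variety has fibers of positive dimension over a general point of
$V^*$. Using (b), we factor a nonzero differential operator in $g$ variables
through a space of holomorphic functions of fewer variables. This is impossible
by a counting argument which goes back to Kolmogorov \cite{Ko}. It follows that
$\widehat M$ agrees with transforms of holonomic modules outside a set of
codimension two. The second part uses a theorem of Simpson to confine the
discrepancy to linear subvarieties, where induction on $g$ applies.

The paper is arranged as follows. Section \ref{prelim} collects the results we
quote. Section \ref{exp} proves that (b) and (c) are equivalent. Sections
\ref{solutions} and \ref{hol} carry out the two parts just described. Section
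\ref{vb} treats vector bundles. Section \ref{per} treats periods, and ends with
the examples of a curve and of the Fano surface.

\section{The two transforms}\label{prelim}

We follow the notation of \cite{Ro}. Thus $\cP$ is the Poincar\'e sheaf on
$X\times Y$, the projections are $\alpha_1,\alpha_2$,
$\cS_2(G)=\alpha_{1*}(\cP\otimes\alpha_2^*G)$, and $\cS_1$ is Mukai's functor in
the opposite direction. We identify sheaves on $\xnat$ with $\cA$-modules. The
algebra $\cA$ is filtered, with $\Gr\cA=\cO_X\otimes\operatorname{Sym}V$. All
$\cD$-modules are algebraic left modules. We fix an invariant volume form on
$Y$, and place de Rham complexes in degrees $-g,\dots,0$.

The transform is $\widehat M=R\cS_2(M)$. Equivalently \cite{L2}, it is the
derived direct image of the relative de Rham complex of
$\cA\otimes\cP\otimes\alpha_2^*M$, formed with the universal connection. A
section of $\cP\otimes\alpha_2^*M$ corresponds to its product with the volume
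form. We write $\cP_x$ for the line bundle with connection given by
$x\in\xnat$.

\begin{RL}
The functor $M\mapsto\widehat M$ is an equivalence of bounded coherent derived
categories, with inverse $R\cS_1[g]$. It takes $\cD\otimes E$ to
$\cA\otimes R\cS_2(E)$, and convolution to derived tensor product.

Let $f:Y\to Y'$ be the quotient by an abelian subvariety, let $x\in\xnat$, and
let $\iota:X'^{\natural}\to\xnat$ be the embedding $x'\mapsto x\otimes f^*x'$.
Then $L\iota^*\widehat M$ is the transform of $f_+(M\otimes\cP_x)$, and
$\iota_*\widehat{M'}$ is a shift of the transform of
$f^*M'\otimes\cP_x^{-1}$.
\end{RL}
\begin{proof} \cite[\S\S4,6]{Ro} and \cite[\S3]{L2}. \end{proof}

The images of the maps $\iota$ are called {\it linear subvarieties}.

\begin{Sim}
A subset which is Zariski closed both in $\xnat$ and in $T$ is a finite union of
linear subvarieties.
\end{Sim}
\begin{proof} \cite[Theorem 3.1]{Si}. \end{proof}

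Let $\cR=p_!\C$, a local system of free $R$-modules of rank one on $Y$. Then
$\Al(M)=R\Gamma(Y,\DR(M)\otimes\cR)$. We normalize $\chi_x$ so that
$\cR\otimes_R\C_{\chi_x}$ is the sheaf of flat sections of $\cP_x$. By GAGA the
two transforms have the same derived fibers:
\begin{equation}\label{fiber}
\widehat M\lot\C_x\ =\ R\Gamma(Y,\DR(M\otimes\cP_x))\ =\ \Al(M)\lot_R\C_{\chi_x}.
\end{equation}
Let $\cT$ be the class of complexes satisfying condition (b).

\begin{Lem}\label{class}
The class $\cT$ contains the holonomic complexes. It is stable under shifts,
cones, and the functors $M\mapsto f_+(M\otimes\cP_x)$. If $M\in\cT$, then the
cohomology sheaves of $\widehat M$ are locally free outside a finite union of
proper linear subvarieties.
\end{Lem}
\begin{proof}
If $M$ is holonomic, each cohomology sheaf of $\DR(M)$ is constructible for some
triangulation of $Y$ \cite{Ka}, \cite[Ch.~VIII]{KS}. Its finite cochains on $V$
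form a bounded complex of free $R$-modules of finite rank. Hence $M\in\cT$.
Stability under shifts and cones is clear. Since $\DR$ commutes with proper
direct images of coherent modules \cite[\S4.7]{HTT}, we have
$\Al(f_+(M\otimes\cP_x))=\Al(M)\lot_RR'$, where $R'$ is the quotient of $R$
corresponding to $\iota$. Finally, by \eqref{fiber} the locus where some
cohomology group of the derived fiber exceeds its generic dimension is closed
for both algebraic structures. Now apply Simpson's theorem.
\end{proof}

Fix an ample line bundle $\Theta$ on $Y$ and an integer $n_0\ge1$. Every
$M\in D^b_{coh}(\cD_Y)$ is represented by a bounded above complex
\begin{equation}\label{res}
\cdots\too\cD\otimes E^{j}\too\cD\otimes E^{j+1}\too\cdots ,
\end{equation}
in which each $E^j$ is a finite sum of bundles $\Theta^{-n}$ with $n\ge n_0$.
Then $\DR(M)$ is represented by the complex $E^\bullet$, whose differentials are
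differential operators. Put $L_j=(E^j)^*$. The adjoint operators
$L_{j+1}\to L_j$ make $L_\bullet$ the solution complex of $M$.

We need the following standard facts on nuclear Fr\'echet spaces and their
strong duals, which we call FN and DFN spaces \cite{Gr}, \cite{RR}. The open
mapping theorem holds in both classes. An exact complex of FN (resp.\ DFN)
spaces, with continuous differentials, remains exact on passing to duals. It
also remains exact on taking the completed tensor product with an FN (resp.\
DFN) space. We give $R$ its finest locally convex topology. It is then DFN, and
every linear map out of it is continuous.

Lastly, we recall how good filtrations behave under direct image; compare
\cite{L1} and \cite[\S7]{Ro}. Let $\Psi^i$ be $R^i\cS_1$, $R^i\cS_2$, or the
$i$-th cohomology of the functor \eqref{Psi} below. Let $G$ be a coherent
$\cA$-module or $\cD$-module, as appropriate, with good filtration $\{G_k\}$.
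By properness, $\Psi^i(\Gr G)$ is a coherent sheaf on $Y\times V^*$ or
$X\times V^*$.

\begin{Lem}\label{filt}
The images of the $\Psi^i(G_k)$ form a good filtration of $\Psi^i(G)$, and
$\Gr\Psi^i(G)$ is a subquotient of $\Psi^i(\Gr G)$. Outside the support of
$\Psi^1(\Gr G)$ one has $\Gr\Psi^0(G)=\Psi^0(\Gr G)$.
\end{Lem}
\begin{proof}
Consider $N^i=\bigoplus_k\Psi^i(G_k)$ as a module over the Rees algebra, with
parameter $t$. There are exact sequences
\[
0\too N^i/tN^i\too\Psi^i(\Gr G)\too\ker(t\,|\,N^{i+1})\too0 .
\]
They show that $N^i$ is coherent, and give the first assertion. The $t$-torsion
submodule $N\subset N^1$ is killed by a power of $t$, and $N/tN$ embeds in
$\Psi^1(\Gr G)$. Each $t^kN/t^{k+1}N$ is a quotient of $N/tN$, and
$\ker(t\,|\,N^1)$ is filtered by subsheaves of these. As $N^0$ has no
$t$-torsion, the second assertion follows.
\end{proof}

\section{Sections of exponential type}\label{exp}

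Over a small open set $U\subset X$, a holomorphic section of $\pi$ identifies
$\pi^{-1}(U)$ with $U\times V^*$. The connection at $(u,\omega)$ is the
connection at $(u,0)$ plus $\omega$. The flat sections $e_x$ of $p^*\cP_x$,
normalized at the origin of $V$, therefore satisfy
\begin{equation}\label{gauge}
e_{(u,\omega)}(z)=e^{-\omega(z)}\,e_{(u,0)}(z) .
\end{equation}
In particular $1+|x|$ and $1+|\omega|$ are comparable over compact subsets of
$U$. Let $\Exp$ be the space of entire functions of exponential type on $V^*$.
It is DFN, being the dual of $\cO(V)$, and the stalks of $\cE$ are the DFN
spaces $\cE_u=\cO^{an}_{X,u}\hot\Exp$.

\begin{Lem}\label{fourier}
Let $B$ be a Banach space, and let $\cE(B)$ be the sheaf of $B$-valued functions
of exponential type. Then $H^0(X,\cE(B))=B\otimes R$, and $H^i(X,\cE(B))=0$ for
$i>0$.
\end{Lem}
\begin{proof}
Write a character of $\Lambda$ as $\exp(\zeta-\bar\zeta+\omega)$, where $\zeta$
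is an antilinear form on $V$ and $\omega$ is a linear form. The unitary
character $u=\exp(\zeta-\bar\zeta)$ and the form $\omega$ are uniquely
determined. This identifies $\xnat$ with $X\times V^*$ as a smooth manifold.
Here $\zeta$ is a holomorphic coordinate on $X$, and
$(\zeta,\omega-\bar\zeta)$ are holomorphic coordinates on $\xnat$.

Let $\Exp_c$ be the Banach space of entire $f:V^*\to B$ with
$\sup\|f(\omega)\|e^{-c|\omega|}<\infty$. By Cauchy's estimates the operators
$\partial_i=\partial/\partial\omega_i$ are bounded on it, and their
exponentials are the translations. So the spaces $\Exp_c$ on the fibers of $\pi$
form a holomorphic Banach bundle on $X$. The sheaf $\cE(B)$ is the union over
$c$ of the sheaves of sections of these bundles. As $X$ is compact, its
cohomology is computed by the union of their Dolbeault complexes.

Expand a smooth section in a Fourier series
$\sum_\lambda u(\lambda)f_\lambda(\omega)$, with $f_\lambda$ rapidly decreasing
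in $\Exp_c$. On the coefficient of $u(\lambda)$, the Dolbeault complex is the
Koszul complex of the operators $\partial_i-z_i(\lambda)$, where
$z_1,\dots,z_g$ are the coordinates on $V$. For all but finitely many $\lambda$,
one of these operators has an inverse of norm at most $1$ on $\Exp_c$. This
gives contractions which preserve rapid decrease. For each remaining $\lambda$,
multiplication by $e^{-\omega(\lambda)}$ converts the complex into the
holomorphic de Rham complex of $V^*$, at the cost of increasing $c$. The radial
homotopy preserves exponential type, so only the constants survive. They
correspond to the functions $b\,u(\lambda)e^{\omega(\lambda)}=b\,\chi_x(\lambda)$
with $b\in B$.
\end{proof}

Fix a resolution \eqref{res}. Cover $Y$ by the interiors of finitely many closed
balls $K_i$, so small that all nonempty intersections $K_I$ are convex. The
space $E^j(K_I)$ of germs of holomorphic sections along $K_I$ is DFN. Given a
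DFN space $B$ on which $\Lambda$ acts continuously, let $C(B)$ be the total
\v Cech complex with terms
\begin{equation}
\bigl(E^j(K_I)\hot B\bigr)\otimes_R\cR(K_I) .
\end{equation}
By Cartan's Theorem B, the complex $C(R)$ represents $\Al(M)$.

\begin{Lem}\label{kunneth}
Let $P\to C(R)$ be a quasi-isomorphism, where $P$ is a bounded above complex of
free $R$-modules of finite rank. Then $P\otimes_RB\to C(B)$ is a
quasi-isomorphism.
\end{Lem}
\begin{proof}
The cone of $P\to C(R)$ is an exact complex of DFN spaces, so it remains exact
after applying $\hot B$. Let $\lambda\in\Lambda$ act on the result by
$\lambda\otimes\lambda^{-1}$. Each term has the form $(N\hot B)\otimes R$ for
some DFN space $N$. It is thus an induced module, and has no higher group
homology. Since the complex is bounded above, its coinvariants form an exact
complex. That complex is the cone of $P\otimes_RB\to C(B)$.
\end{proof}

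\begin{Prop}\label{compare}
For every $M\in D^b_{coh}(\cD_Y)$,
\begin{equation}\label{global}
R\Gamma(X,\widehat M^{exp})\simeq\Al(M) .
\end{equation}
If $M\in\cT$, then $\widehat M^{exp}\simeq\Al(M)\lot_R\cE$.
\end{Prop}
\begin{proof}
Using the universal connection, let the differentials of $E^\bullet$ act on the
pullback of $\cP\otimes E^\bullet$ to $\xnat\times Y$. Take the \v Cech complex
in the $Y$-direction for the cover $\{K_i\}$, and push it down to $X$. Inside it
lie the subcomplex $\cC^{pol}$ of holomorphic sections which are polynomial in
$\omega$, and the subcomplex $\cC$ of those which have exponential type in
$\omega$. Both conditions are understood locally uniformly on $X\times Y$, in
frames coming from $X\times Y$. By GAGA and Theorem B, $\cC^{pol}$ represents
the analytification on $X$ of the complex of $\cA$-modules $\widehat M$. Thus we
have a morphism
\begin{equation}\label{toC}
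\widehat M^{exp}\too\cC .
\end{equation}

We claim that this is an isomorphism. It suffices to treat a single term
$E=E^j$. Fix $u\in X$, and let $C_0$ be the \v Cech complex of germs of sections
of $\cP\otimes E$ along the sets $\{u\}\times K_I$. Its only cohomology is a
free $\cO^{an}_{X,u}$-module of some finite rank $r$, in degree $g$. Choosing
cocycles gives a continuous quasi-isomorphism
$(\cO^{an}_{X,u})^r[-g]\to C_0$ of DFN complexes. Now
\[
\cC^{pol}_u=C_0\otimes\operatorname{Sym}V,\qquad \cC_u=C_0\hot\Exp .
\]
Hence both complexes have cohomology only in degree $g$, and the same cocycles
form a basis over $\cO^{an}_{X,u}\otimes\operatorname{Sym}V$ and over $\cE_u$
respectively. The claim follows.

By \eqref{gauge}, exponential type may equally well be tested in the flat frames
$e_x$. In those frames the transition functions are those of $\cR$, so
$\cC_u=C(\cE_u)$. Each term of $\cC$ is a finite sum of sheaves
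$\varinjlim\cE(B)$, where $B$ runs through the spaces of bounded sections of
$E^j$ on neighborhoods of $K_I$. Lemma \ref{fourier} then gives
$R\Gamma(X,\cC)=C(R)$, which is \eqref{global}.

If $M\in\cT$, choose $P\to C(R)=\Gamma(X,\cC)$ as in lemma \ref{kunneth}. By
that lemma, the induced map $P\otimes_R\cE\to\cC$ is a quasi-isomorphism on
every stalk.
\end{proof}

\begin{Cor}\label{bc}
Conditions {\rm(b)} and {\rm(c)} of theorem \ref{main} are equivalent.
\end{Cor}
\begin{proof}
The ring $R$ is regular, and finitely generated projective $R$-modules are free
\cite{Sw}. So under (b), $\Al(M)$ is represented by a bounded complex of free
modules of finite rank, and (c) follows from proposition \ref{compare}. The
converse follows from \eqref{global}, since $R\Gamma(X,\cE)=R$.
\end{proof}

\section{Entire solutions and the characteristic variety}\label{solutions}

The following lemma is a variant of Kolmogorov's proof \cite{Ko} that spaces of
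holomorphic functions in different numbers of variables are not isomorphic. We
write $\|\cdot\|_K$ for the supremum norm on $K$.

\begin{Lem}\label{width}
Let $Q$ be a nonzero differential operator on $V$ with entire coefficients. Let
$W$ be a complex manifold of dimension less than $g$, and let
$B:\cO(V)\to\cO(W)^r$ be continuous and linear. Then it is impossible that for
every compact $K\subset V$ there be a compact $K'\subset W$ and a constant $C$
with
\[
\|Qf\|_K\le C\,\|Bf\|_{K'}\quad\text{for all } f\in\cO(V).
\]
\end{Lem}
\begin{proof}
Suppose such estimates hold. A suitable iterated commutator of $Q$ with
coordinate functions is multiplication by a nonzero entire function $h$. So
$hf=\sum_iu_i\,Q(v_if)$ for finitely many polynomials $u_i,v_i$. Put
$B_1f=(B(v_if))_i$, and let $K_0$ be a closed ball on which $h$ has no zero.
Then
\[
\|f\|_{K_0}\le C\,\|B_1f\|_{K_1}
\]
for some compact $K_1\subset W$. Cover $K_1$ by finitely many coordinate balls
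whose doubles lie in a compact set $K_2$. By continuity,
$\|B_1f\|_{K_2}\le C'\|f\|_{K_3}$, where $K_3$ is the ball obtained by dilating
$K_0$ by some factor $a$. If $f$ is a polynomial of degree at most $k$, then
$\|f\|_{K_3}\le a^k\|f\|_{K_0}$.

Choose an integer $b$ with $2^b>a$. To ask that $B_1f$ vanish to order $bk$ at
the centers of our balls is to impose $O(k^{g-1})$ linear conditions. For large
$k$ they are satisfied by a nonzero polynomial $f$ of degree at most $k$. The
Schwarz lemma gives $\|B_1f\|_{K_1}\le2^{-bk}\|B_1f\|_{K_2}$. Hence
$1\le CC'(2^{-b}a)^k$ for all large $k$, which is absurd.
\end{proof}

The characteristic variety of a coherent $\cD_Y$-module lies in
$T^*Y=Y\times V^*$. Call the module {\it generically finite} if the fiber of its
characteristic variety over a general $\xi\in V^*$ is finite, and {\it
degenerate} if that fiber is empty. Holonomic modules are generically finite.

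\begin{Prop}\label{finite}
If $M\in\cT$, then every cohomology module of $M$ is generically finite.
\end{Prop}
\begin{proof}
Let $d$ be the largest dimension of the general fiber of $\Ch(H^lM)\to V^*$, as
$l$ varies, and suppose $d\ge1$. Let $Z\subset Y$ be a smooth complete
intersection of $d$ very ample divisors. Let $pr,q:Y\times Z\to Y$ be the first
projection and the sum. For a complex of $\cD_Y$-modules $N$, the vector fields
along the first factor act on $q^*N$. We obtain a complex of $\cD_Y$-modules
\begin{equation}\label{Psi}
\Psi(N)=Rpr_*(q^*N\otimes\omega_Z) .
\end{equation}
By the {\it rank} of a coherent $\cD_Y$-module we mean its dimension over the
skew field of fractions of $\cD_Y$. This is also the generic rank of its
associated graded sheaf on $T^*Y$.

\medskip\noindent{\it Step 1. Some cohomology module of $\Psi(M)$ has positive
rank.} Let $N=H^lM$, with a good filtration. The fiber of the support of
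$q^*\Gr N$ over $(w,\xi)\in Y\times V^*$ is
\[
Z\cap(\Ch(N)_\xi-w) .
\]
For general $(w,\xi)$ this is finite, since $\dim Z+d=g$. It is nonempty when
$\dim\Ch(N)_\xi=d$, by the choice of $Z$. By lemma \ref{filt}, $H^i\Psi(N)$ has
rank zero for $i\ne0$, and $H^0\Psi(N)$ has positive rank for at least one $l$.
The spectral sequence $H^i\Psi(H^lM)\Rightarrow H^{i+l}\Psi(M)$ now gives the
assertion.

\medskip\noindent{\it Step 2. An operator which factors through the cohomology
of the solution complex.} Choose \eqref{res} with $n_0$ so large that no
translate of any $L_j$ has higher cohomology on $Z$. Put $\cL_j=pr_*q^*L_j$.
These are vector bundles, and the differential operators of $L_\bullet$ make
$\cL_\bullet$ a complex. By relative Serre duality, a shift of $\Psi(M)$ is
represented by $\cD\otimes\cL_\bullet^*$, whose solution complex is
$\cL_\bullet$. Let
\[
\cL_{j+1}\overset{\delta'}\too\cL_j\overset{\delta}\too\cL_{j-1}
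\]
be a place at which $\cD\otimes\cL_\bullet^*$ has cohomology of positive rank.

Trivialize these three bundles on the complement $U$ of an ample divisor. Then
$\delta$ and $\delta'$ are matrices over the noetherian domain $\cD(U)$. By
linear algebra over its skew field of fractions, there are a row $\alpha$ and a
column $\beta$ with
\begin{equation}\label{ab}
\alpha\delta'=0,\qquad\delta\beta=0,\qquad Q=\alpha\beta\ne0 .
\end{equation}
Clearing denominators on the left of $\alpha$ and on the right of $\beta$, we may
assume that their entries lie in $\cD(U)$. Let $\theta$ be an entire function on
$V$ whose divisor is $p^{-1}(Y-U)$. Replace $\alpha$ by $\theta^m\alpha$ and
$\beta$ by $\beta\theta^m$, with $m$ large. They become holomorphic differential
operators $p^*\cL_j\to\cO_V$ and $\cO_V\to p^*\cL_j$, and \eqref{ab} still
holds.

\medskip\noindent{\it Step 3. The solution complex is small.} By Serre duality
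on $V$ \cite{Se}, $H^i_c(V,p^*E^j)$ vanishes for $i\ne g$ and is the dual of
$\Gamma(V,p^*L_j)$ for $i=g$. So $\Al(M)[g]$ is represented by the dual of
$\Gamma(V,p^*L_\bullet)$. As $M\in\cT$, this dual receives a quasi-isomorphism
from a bounded above complex with terms $R^{r_j}$, $r_j<\infty$. Transposing, we
get a continuous equivariant quasi-isomorphism of FN complexes
\[
\Gamma(V,p^*L_\bullet)\too(\C^\Lambda)^{r_\bullet} .
\]
Let $W=p^{-1}(Z)$, and apply $\hot\,\cO(W)$. The result is a quasi-isomorphism
\begin{equation}\label{tensored}
\Gamma(V\times W,\,p^*L_\bullet)\too\operatorname{Map}(\Lambda,\cO(W))^{r_\bullet},
\end{equation}
equivariant for the diagonal action of $\Lambda$.

The terms on the right are coinduced. They have no higher group cohomology, and
their invariants are $\cO(W)^{r_j}$. On the left, $V\times W$ is Stein, and
$(y,z)\mapsto(y-z,p(z))$ identifies its quotient by $\Lambda$ with $V\times Z$.
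Hence the group cohomology of the $j$-th term is $H^i(V\times Z,q^*L_j)$. By the
choice of $n_0$, this vanishes for $i>0$ and equals $\Gamma(V,p^*\cL_j)$ for
$i=0$. Both complexes in \eqref{tensored} are bounded below in cohomological
degree. Taking invariants therefore gives a continuous quasi-isomorphism
\[
\varphi:\Gamma(V,p^*\cL_\bullet)\too\cO(W)^{r_\bullet} .
\]

\medskip\noindent{\it Step 4. The contradiction.} Let $S$ and $S'$ be the spaces
of cycles at place $j$ in the source and the target of $\varphi$, and let
$\partial$ be the differential of the target. The map
\[
S\oplus\cO(W)^{r_{j+1}}\too S',\qquad(s,t)\mapsto\varphi(s)+\partial t,
\]
is a surjection of Fr\'echet spaces. If $(s,t)$ lies in its kernel, then $s$ is a
boundary, so $\alpha s=0$. By the open mapping theorem there is a continuous map
$\psi:S'\to\cO(V)$ with $\alpha=\psi\varphi$ on $S$. Since $\beta$ takes values
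in $S$, we have $Q=\psi\circ(\varphi\beta)$. This contradicts lemma \ref{width},
applied to $B=\varphi\beta$, because $\dim W=g-d<g$.
\end{proof}

\section{Holonomicity}\label{hol}

A generically finite module need not be holonomic, because its characteristic
variety may have large components which do not dominate $V^*$. We first show
that such components affect the transform only in codimension two.

\begin{Lem}\label{codim}
Let $N$ be generically finite. Then the support of $H^i(\widehat N)$ has
codimension at least $2$ for $i\ne0$. If $N$ is degenerate, the same holds for
$i=0$.
\end{Lem}
\begin{proof}
Let $F$ be one of the sheaves in question. The sheaf $R^i\cS_2(\Gr N)$ vanishes
over those $\xi$ for which $\Ch(N)_\xi$ is empty or has dimension less than $i$.
By lemma \ref{filt}, $F$ has a good filtration with $\Gr F$ supported in
$X\times S$, where $S$ is a proper closed subset of $V^*$.

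Suppose the support of $F$ contains a prime divisor $\Sigma$. Since $\pi$ is an
affine bundle, $\operatorname{Pic}\xnat=\operatorname{Pic}X$. Thus $\Sigma$ is the
divisor of a section $h$ of $\cA\otimes L$, for some line bundle $L$ on $X$. Let
$\sigma\in\operatorname{Sym}^kV\otimes H^0(X,L)$ be the leading term of $h$. The
support of $\Gr F$ is the common zero set of the leading terms of the
annihilator of $F$. Locally on $X$, every element of that annihilator is a
multiple of $h$. So the zero set of $\sigma$ lies in $X\times S$. For
$\xi\notin S$, it follows that $\sigma(\xi)$ is a nowhere vanishing section of
$L$. Hence $L$ is trivial, and $h$ is a regular function on $\xnat$. By lemma
\ref{fourier} it belongs to $R$. As it grows only polynomially in $|x|$, it is
constant, a contradiction.
\end{proof}

\begin{Lem}\label{part}
If $N$ is generically finite, there is a morphism $N_0\to N$ with $N_0$
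holonomic, whose kernel and cokernel are degenerate.
\end{Lem}
\begin{proof}
Let $\Delta$ be the duality functor. Comparison with
$R\mathcal Hom(\Gr N,\cO_{T^*Y})$ gives the following standard facts
\cite[\S2.6 and App.~D]{HTT}. The complex $\Delta N$ lies in degrees $\le0$, and
$H^0(\Delta N)$ is holonomic. For $e\ge0$, the characteristic variety of
$H^{-e}(\Delta N)$ lies in the union of the components of $\Ch(N)$ of dimension
at least $g+e$.

By hypothesis no component of dimension greater than $g$ dominates $V^*$. So
$\tau_{<0}\Delta N$ has degenerate cohomology, and hence so does its dual. That
dual is the cone of the natural map $N_0=\Delta H^0(\Delta N)\to N$.
\end{proof}

\begin{Cor}\label{approx}
Suppose that all cohomology modules of $M$ are generically finite. Then for each
$l$ there is a holonomic module $N_0$ such that
$H^l(\widehat M)\simeq H^0(\widehat{N_0})$ outside a closed subset of codimension
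at least $2$.
\end{Cor}
\begin{proof}
Outside such a subset, lemma \ref{codim} shows that the spectral sequence
$H^i(\widehat{H^lM})\Rightarrow H^{i+l}(\widehat M)$ is concentrated at $i=0$.
Now apply lemma \ref{part} to $N=H^lM$, and lemma \ref{codim} to the kernel and
cokernel.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In view of lemma \ref{class}, proposition \ref{compare} and corollary \ref{bc},
it remains to prove that (b) implies (a). We use induction on $g$, the case
$g=0$ being trivial. Let $\cH\subset\widehat\cT$ denote the transforms of the
holonomic complexes and of $\cT$. Both classes are stable under cones. The class
$\cH$ is also stable under direct summands and derived tensor products, and it
contains the structure sheaves and ideal sheaves of linear subvarieties.

Let $Z=Z_1\cup\dots\cup Z_s$ be a union of proper linear subvarieties, with ideal
sheaf $I$ and complement $U$. Put $J=I_{Z_1}\lot\cdots\lot I_{Z_s}$, and let
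$J_n\in\cH$ be its $n$-th derived tensor power. The natural map $J_n\to\cO$
factors through $I^n$ and is an isomorphism on $U$. Let $K_n$ be its cone. We
claim that
\begin{equation}\label{Kn}
F\in\widehat\cT\quad\Longrightarrow\quad F\lot K_n\in\cH .
\end{equation}
Indeed, $K_n$ is an iterated extension of objects $\cO_{Z_i}\lot H$ with
$H\in\cH$. If $\iota$ is the embedding of $Z_i$, then
$F\lot\cO_{Z_i}=\iota_*L\iota^*F$. By lemma \ref{class} and the inductive
hypothesis, $L\iota^*F$ is the transform of a holonomic complex. The same is then
true of $\iota_*L\iota^*F$, which proves \eqref{Kn}. We shall also use Deligne's
formula \cite{D1}: for $G\in D^b_{coh}(\cO_{\xnat})$,
\begin{equation}\label{deligne}
\varinjlim_n\Hom(I^n,G)=H^0(U,G) .
\end{equation}

Now let $F\in\widehat\cT$. We show that $F\in\cH$ by a second induction, on the
sum of the ranks of its cohomology sheaves.

If the sum is zero, then by lemma \ref{class} we may choose $Z$ to contain the
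support of $F$. Apply \eqref{deligne} to the identity section of
$G=R\mathcal Hom(F,F)$. It shows that $J_n\lot F\to F$ vanishes for large $n$.
So $F$ is a direct summand of $F\lot K_n$, and lies in $\cH$ by \eqref{Kn}.

Otherwise, let $l$ be the least degree in which $H^l(F)$ has positive rank. By
proposition \ref{finite} and corollary \ref{approx}, there is a holonomic module
$N_0$ with $H^0(\widehat{N_0})\simeq H^l(F)$ outside codimension $2$. Choose $Z$
so that both $F$ and $\widehat{N_0}$ have locally free cohomology on $U$. Then
$\widehat{N_0}|_U$ is a vector bundle in degree $0$ by lemma \ref{codim}, the
isomorphism extends over $U$, and $H^l(F)$ is the lowest cohomology sheaf of
$F|_U$. We obtain a morphism $\widehat{N_0}[-l]|_U\to F|_U$ which is an
isomorphism on $H^l$. By \eqref{deligne} it extends to a morphism
\[
J_n\lot\widehat{N_0}[-l]\too F
\]
for some $n$. The source lies in $\cH$. The cone lies in $\widehat\cT$ and has a
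smaller sum of ranks, so it too lies in $\cH$. Therefore $F\in\cH$.
\end{proof}

\section{Vector bundles}\label{vb}

We need a version with parameters of a classical division lemma.

\begin{Lem}\label{divide}
Let $U\subset X$ be open and connected, and let $f,h\in\cE(U)$ with $h\ne0$. If
$f/h$ is holomorphic, then $f/h\in\cE(U)$.
\end{Lem}
\begin{proof}
The question is local on $U$. Choose coordinates $(u,\omega)$ centered at a point
where $h\ne0$, such that the given point of $U$ lies in $\{|u|<1\}$ and
$\{|u|\le2\}\subset U$. For $\rho\ge1$ consider $\log|h(u,\rho\omega)|$ on the set
$\{|u|\le2,\ |\omega|\le2\}$. It is plurisubharmonic, it is bounded above by
$C\rho$, and its value at the origin does not depend on $\rho$. So its $L^1$ norm
is $O(\rho)$. The positive part of $\log|(f/h)(u,\rho\omega)|$ then has $L^1$ norm
$O(\rho)$ as well. By the mean value inequality it is $O(\rho)$ on
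$\{|u|\le1,\ |\omega|\le1\}$.
\end{proof}

Recall from \cite{Mu} that the homogeneous bundles on $X$ are exactly the
transforms of the sheaves of finite length on $Y$.

\begin{proof}[Proof of Theorem \ref{bundles}]
$(2)\Rightarrow(1)$. The frame is a map $\cE^r\to F^{exp}$ whose determinant has
no zeros. By lemma \ref{divide} it is an isomorphism, so theorem \ref{main}
applies.

$(1)\Rightarrow(3)$. By corollary \ref{approx}, $F$ agrees outside codimension $2$
with $F_0=\cS_2(N_0)$ for a holonomic module $N_0$. As $F$ is locally free, the
isomorphism extends to a map $F_0\to F$. This map is an isomorphism wherever
$F_0$ is locally free, and hence outside a finite union of proper linear
subvarieties. For general $\xi$, the sheaf $\Gr N_0$ has finite length on
$Y\times\{\xi\}$. So by lemma \ref{filt} and generic base change, $F_0$ has a
good filtration as in (3).

A proper linear subvariety is an affine bundle over its image in $X$, modeled on
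a proper subspace of $V^*$. The graded sheaves of the kernel and the cokernel of
$F_0\to F$ therefore vanish over a general $\xi$. Give the image $F'$ the
quotient filtration, and let $\{G_k\}$ be any good filtration of $F$. For large
$m$, the good filtration $\{F'_k+G_{k-m}\}$ of $F$ induces the given one on $F'$.
It satisfies (3).

$(3)\Rightarrow(2)$. Write $F=\widehat M$. By lemma \ref{filt} applied to $\cS_1$,
and generic base change, the cohomology modules of $M$ are generically finite. By
corollary \ref{approx}, $F$ is the double dual of $H^0(\widehat{N_0})$ for a
holonomic module $N_0$. Let $P=H^0\Al(N_0)$. Extending scalars in proposition
\ref{compare} from $\cE$ to holomorphic functions, we see that $P$ and
$H^0(\widehat{N_0})$ define the same analytic sheaf. Hence so do $P^{**}$ and $F$.
It follows that $P^{**}$ is projective, and so free \cite{Sw}. A basis of
$P^{**}$ is a holomorphic frame of $F$.

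It remains to check the growth. Locally on $X$, represent $\widehat{N_0}$ by a
bounded above complex $G^\bullet$ of free $\cA$-modules of finite rank. An
element of $P$ is locally represented by a cycle in $\cE\otimes G^0$. The map to
$F$ from the cycles of $G^0$ extends to all of $G^0$ after multiplication by a
nonzero section of $\cA$. Moreover, every element of $P^{**}$ has a nonzero
$R$-multiple which comes from $P$. So the components of our frame are holomorphic
quotients of functions of exponential type, and lemma \ref{divide} applies.
\end{proof}

\noindent{\bf Remark}\ \ The growth condition cannot be dropped. Let $g=1$ and let
$L$ be an ample line bundle on $X$. The bundle $\pi^*(L\oplus L^{-1})$ is
topologically trivial on $(\C^*)^2$, so it is holomorphically trivial by the
Oka--Grauert principle. It is the transform of a sum of shifts of modules
$\cD\otimes E$, with $E$ a vector bundle, and these are not holonomic.

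\section{Twisted periods}\label{per}

Put $K_{dR}=\C(\xnat)$ and $K_B=\C(T)$. For a holonomic module $M$, let
$H_{dR}(M)$ be the stalk of $H^0(\widehat M)$ at the generic point, and let
$H_B(M)=H^0\Al(M)\otimes_RK_B$. By lemma \ref{codim} and \eqref{fiber}, both are
exact functors. At a general point $x$, both specialize to
\[
H_x(M)=H^0(Y,\DR(M\otimes\cP_x)) .
\]
Given $\eta\in H_{dR}(M)$ and $\gamma\in H_B(M)^*$, the pairing
$\langle\gamma,\eta\rangle$ is thus a function of $x$. It is meromorphic by
proposition \ref{compare}. The twisted period matrix is obtained by letting
$\gamma$ and $\eta$ run through bases.

On an algebraic torus, the analogous integrals satisfy difference equations in
the parameter \cite{LS}, and their relations can be studied through those
equations. Here we use instead the fact that they are Laplace transforms in
$\omega$. The form of the next statement is borrowed from the theory of periods of
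$1$-motives \cite{HW}.

\begin{Thm}\label{relations}
If $\langle\gamma,\eta\rangle$ vanishes identically, then there is a submodule
$N\subset M$ such that $\eta\in H_{dR}(N)$ and $\gamma$ vanishes on $H_B(N)$.
\end{Thm}
\begin{proof}
We are free to multiply $\eta$ and $\gamma$ by nonzero elements of $K_{dR}$ and
$K_B$ respectively. So we may assume that $\eta$ is regular over an affine open set
$U\subset X$, which means that $\eta\in\Gamma(U\times Y,\cP\otimes\alpha_2^*M)$.
For $u\in U$ it gives a map $\cP_u^{-1}\to M$. Expressing this in the frame
$e_{(u,0)}$ of \eqref{gauge}, we obtain a section $\eta_u$ of $p^*M^{an}$. In the
flat frame at $x=(u,\omega)$, the pullback to $V$ of the class $\eta(x)\in H_x(M)$
is represented by $e^{\omega}\eta_u$ times the volume form.

Represent $\DR(M)$ by a bounded complex of sheaves constructible for a
triangulation of $Y$ \cite[Ch.~VIII]{KS}. Then $\Al(M)$ is represented by the
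complex of finite cochains on $V$, and its $R$-dual is the complex of finite
chains. So we may assume that $\gamma$ is the class of a finite cycle. Let
$K\subset V$ be a closed ball containing its support. The cycle defines a linear
form $\gamma_0$ on
\begin{equation}\label{ball}
H^0(K,p^{-1}\DR(M))=\Gamma(K,p^*M^{an})\Big/\sum_i\partial_i\,\Gamma(K,p^*M^{an}),
\end{equation}
where now $\partial_i=\partial/\partial z_i$. The equality holds by Theorem B. For
general $x$, the form $\gamma(x)$ is restriction to $K$ in the flat frame,
followed by $\gamma_0$.

The space \eqref{ball} has finite dimension by constructibility. A good
filtration makes $\Gamma(K,p^*M^{an})$ a DFN space on which the $\partial_i$ are
continuous. By the open mapping theorem the subspace in \eqref{ball} is closed,
and so $\gamma_0$ is continuous.

The hypothesis now says that $\gamma_0(e^\omega\eta_u)=0$ for all $\omega\in V^*$
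and all $u$ in a dense subset $U'\subset U$. The exponentials span a dense
subspace of $\cO(K)$, so $\gamma_0$ kills $\cO(K)\eta_u$. Let $N\subset M$ be the
$\cD$-submodule generated by the images of the maps $\cP_u^{-1}\to M$ for
$u\in U'$. The image of $\eta$ in $\cP\otimes\alpha_2^*(M/N)$ vanishes on a dense
set of fibers. It is therefore zero, and $\eta\in H_{dR}(N)$.

Finitely many $\eta_u$ generate $p^*N^{an}$. By Theorem B, every section of
$p^*N^{an}$ along $K$ is a finite sum of terms $\partial^I(f\eta_u)$ with
$f\in\cO(K)$. Each such term is killed by $\gamma_0$. By \eqref{ball} applied to
$N$, the form $\gamma_0$ vanishes on the image of $H^0(K,p^{-1}\DR(N))$. Hence
$\gamma(x)$ vanishes on $H_x(N)$ for general $x$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{periods}]
Call a holonomic module negligible if $H_{dR}$ vanishes on it. Modulo the
negligible ones, holonomic modules form a neutral Tannakian category under
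convolution \cite{KW1}, \cite{Kr2}. By definition, $G(M)$ is the group of the
Tannakian subcategory $\langle M\rangle$ generated by $M$. By the K\"unneth
formula, $H_{dR}$ and $H_B$ are fiber functors on $\langle M\rangle$, over $K_{dR}$
and $K_B$. Their comparison respects tensor products, as one sees on the spaces
$H_x$.

By \cite{D2}, the tensor isomorphisms between these two functors are represented
by an affine scheme $\operatorname{Spec}\Pi$ over $K_{dR}\otimes_\C K_B$. This
scheme is a torsor under a form of $G(M)$, and it is a closed subscheme of the
scheme of linear isomorphisms between $H_{dR}(M)$ and $H_B(M)$. The ring $\Pi$ is
spanned by symbols $(N,\gamma,\eta)$, with $N\in\langle M\rangle$,
$\gamma\in H_B(N)^*$ and $\eta\in H_{dR}(N)$. They are subject to $\C$-bilinearity
and to the relations
\[
(N,\phi^*\gamma,\eta)=(N',\gamma,\phi\eta)\qquad\text{for }\phi:N\to N' .
\]
The comparison gives a homomorphism from $\Pi$ to the field of meromorphic
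functions, taking $(N,\gamma,\eta)$ to $\langle\gamma,\eta\rangle$.

Using direct sums, we can write any element of $\Pi$ as a single symbol. If its
image vanishes, then theorem \ref{relations} and the relation attached to the
inclusion of the submodule show that the symbol is zero. So the homomorphism is
injective. In particular, the compositum of $K_{dR}$ and $K_B$ is the fraction
field of $K_{dR}\otimes_\C K_B$. The field generated over it by the periods of $M$
is the function field of the torsor, which has relative dimension $\dim G(M)$.
\end{proof}

We close with the two varieties which serve as the principal examples in
\cite{Ro}.

\medskip
\noindent{\bf Example: Curves and the Fano surface.}
\medskip

Let $C$ be a smooth nonhyperelliptic curve of genus $g\ge3$ in its Jacobian, and
let $M$ be the direct image of the $\cD_C$-module $\cO_C$. The twisted period
matrix has size $2g-2$. For a suitable translate of $C$ one has
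$G(M)=SL_{2g-2}$ \cite{KW2}. So the entries generate a field of transcendence
degree $(2g-2)^2-1$. The only relation among them is that their determinant lies
in the compositum of $K_{dR}$ and $K_B$.

Now let $S$ be the surface of lines on a smooth cubic threefold, embedded in the
intermediate Jacobian, and let $M$ be the direct image of $\cO_S$. For a suitable
translate of $S$, the group $G(M)$ is $E_6$, acting in dimension $27$ \cite{Kr1}.
Thus the $729$ twisted periods of $S$ generate a field of transcendence degree
exactly $78$.

\end{document}
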